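# Curves through random points and the Calabi-Yau equation

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Taubes built symplectic forms on 4-manifolds with $b^{2+}=1$ by averaging pseudoholomorphic curves through prescribed points. This article determines what such curves converge to. If the points are drawn independently from a volume form, then almost surely every limit of the normalized curves solves Donaldson's Calabi-Yau equation almost everywhere, and the curves converge to the smooth solution whenever there is one. This holds for every tamed almost complex structure. In particular, every compatible symplectic form is a limit of closed curves. The same argument shows that divisors through random points of a projective manifold converge to Yau's metric, which proves a formula conjectured by Berman.

## 1. Introduction

Let $X$ be a closed, connected, oriented 4-manifold with $b^{2+}=1$, and let $J$ be a smooth almost complex structure that is tamed by a symplectic form $\Omega$. Donaldson [D2] asked whether $J$ must be compatible with some symplectic form. He proposed to find one by prescribing a volume form $\sigma$ and solving the Calabi-Yau equation

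$$\omega\wedge\omega=\sigma \tag{1.1}$$

for a $J$-compatible form $\omega$ in the class of $\Omega$. Taubes [T1], [T2] answered the question for generic $J$ by a method that looks unrelated: Seiberg-Witten theory supplies $J$-holomorphic curves through many prescribed points, and he averaged their currents. The question has since been answered in full [OAI]. Smooth solvability of (1.1) is known only under extra hypotheses, for example those of [W] and [TWY].

The first theorem says that the two methods lead to the same object. In its statement, a *divisor* is a finite sum of closed, irreducible $J$-holomorphic subvarieties with positive integer weights, viewed as a current. A *$\sigma$-sample* is a sequence $x_1,x_2,\ldots$ of independent random points, each with distribution $\sigma/\int_X\sigma$. The absolutely continuous part of a positive current $T$ is denoted by $T_{ac}$.

**Theorem 1**: *Suppose that the class $e$ of $\Omega$ is integral, and let $\sigma$ be a smooth volume form with integral $e\cdot e$. Almost every $\sigma$-sample has the following property. For each large $k$, let $\Theta_k$ be any divisor that is dual to $ke$ and contains $x_1,\ldots,x_{N_k}$, where $N_k/k^2\to\frac12 e\cdot e$. Then:*

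- *Every weak limit point $T$ of $\{\frac1k\Theta_k\}$ obeys $T_{ac}\wedge T_{ac}=\sigma$ almost everywhere. The form $T_{ac}$ depends only on $J$, $e$ and $\sigma$.*
- *If (1.1) has a $J$-compatible symplectic solution $\omega$ in the class $e$, then $\frac1k\Theta_k$ converges weakly to $\omega$.*

Such divisors exist for every sample, by Proposition 2.1 below. No genericity is asked of $J$, and there is no restriction on $b^1$. Since any compatible form solves (1.1) for its own volume form, there is the following consequence.

**Corollary 1.1**: *If $b^{2+}=1$, then every $J$-compatible symplectic form on $X$ is a weak limit of positive multiples of divisors.*

The argument also applies to complex manifolds of any dimension, where Yau's theorem [Y] guarantees a smooth solution. Write $dd^c=\frac i\pi\partial\bar\partial$.

**Theorem 2**: *Let $L$ be an ample line bundle on a compact, connected complex manifold $X$ of dimension $n\ge2$. Let $\sigma$ be a smooth volume form with integral $c_1(L)^n$, and let $\omega\in c_1(L)$ be the Kähler form with $\omega^n=\sigma$. Set $N_k=\dim H^0(X;L^k)-1$.*

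- *For almost every $\sigma$-sample and all large $k$, exactly one divisor $D_k\in|L^k|$ contains $x_1,\ldots,x_{N_k}$; and $\frac1kD_k$ converges weakly to $\omega$.*
- *Fix a Hermitian metric on $L$ with curvature form $\omega_0\in c_1(L)$, and a basis $s_0,\ldots,s_{N_k}$ of $H^0(X;L^k)$. Let $\mu=\sigma/\int_X\sigma$ and define*

$$\varphi_k(x_0)=\frac1k\int_{X^{N_k}}\log\big|\det\big(s_i(x_j)\big)_{0\le i,j\le N_k}\big|\;d\mu(x_1)\cdots d\mu(x_{N_k})-c_k, \tag{1.2}$$

*with the constant $c_k$ chosen so that $\int\varphi_k\,d\mu=0$. Then $\varphi_k$ converges in $L^1$ to a function $\varphi$ with $\omega=\omega_0+dd^c\varphi$.*

Formula (1.2) was proposed by Berman [Be1] and conjectured in [Be2]. The latter paper proves an analog in which the points are drawn from a Gibbs measure with inverse temperature $\beta>0$. Independent points are the case $\beta=0$, and I know of no earlier proof of this case in dimension greater than one.

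Both theorems come from one inequality, which needs neither a symplectic form nor a line bundle. (Divisors on a general almost complex manifold are defined in Section 2a.)

**Theorem 3**: *Let $(X,J)$ be a closed almost complex manifold of real dimension $2n\geq 4$, and let $\mu$ be a smooth volume form with integral 1. Almost every $\mu$-sample has the following property. Suppose that $N_i\to\infty$, that $Z_i$ is a divisor containing $x_1,\ldots,x_{N_i}$, and that $N_i^{-1/n}Z_i$ converges weakly to $T$. Then*

$$(T_{ac})^n\ \ge\ n!\,\mu\quad\text{almost everywhere.} \tag{1.3}$$

Theorem 2 shows that the constant $n!$ is sharp, and the sharp constant is what matters. Positivity of intersections is not enough to find it: two of the curves in Theorem 1 meet $k^2e\cdot e$ times, and the prescribed points account for only half of this number.

Here is the other earlier work that is closest to these theorems. Averaging curves to get a compatible form goes back to Gromov [G]. Donaldson's approximately holomorphic submanifolds [D1] converge as currents to the symplectic form, but they are holomorphic only for perturbations of $J$. Zeros of Gaussian random sections converge to the curvature of the metric that defines the Gaussian measure [SZ], so there the limit is part of the input. Fekete configurations are equidistributed for a Monge-Ampère measure [BBW], which is a statement in the direction opposite to Theorem 2. Two tools are borrowed from probability. The determinant argument in Section 3a is a standard device in sequential regression (see [LW]), and the subdivision into cubes in Section 4b follows [BHH].

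I do not prove that (1.1) always has a smooth solution. When no such solution is given, I also do not prove that the singular part of the current $T$ in Theorem 1 vanishes.

## 2. The argument for Theorems 1 and 2

This section deduces Theorems 1 and 2 from Theorem 3 and two propositions. Theorem 3 is proved in Sections 3 and 4.

### a) Conventions

A *divisor* on an almost complex manifold of real dimension $2n$ is a closed, locally integer rectifiable current of dimension $2n-2$ whose tangent planes are almost everywhere complex hyperplanes with their complex orientation. It *contains* a point if the point lies in its support. The divisors in Theorems 1 and 2 are examples. When $J$ is integrable, King's theorem [K] says that the divisors are the effective divisors of complex geometry.

A divisor is a closed, positive current of type $(1,1)$, and so is any weak limit of positive multiples of divisors. Such a current $T$ is a 2-form whose coefficients are measures, and $T_{ac}$ is a non-negative $(1,1)$-form with integrable coefficients. A *Lebesgue point* of $T$ is a point $y$ such that, in coordinates, the total variation of $T-T_{ac}(y)$ on the radius $r$ ball about $y$ is $o(r^{2n})$. Almost every point is a Lebesgue point.

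The symbol $c_0$ denotes a constant greater than 1 whose value may increase from one appearance to the next.

### b) Two propositions

The first proposition is the only input from Seiberg-Witten theory. It is Proposition 2.1 of [T1], together with Proposition 1.1 of [T2] for the case $b^1=2$. Both rest on work of Li and Liu [LL1], [LL2].

**Proposition 2.1**: *Let $(X,\Omega)$ be a closed symplectic 4-manifold with $b^{2+}=1$ and canonical class $c$. Suppose that $e\in H^2(X;\mathbb Z)$ obeys $e\cdot e>0$ and $e\cdot[\Omega]>0$. If $k$ is large and $J$ is tamed by $\Omega$, then any $\frac12(k^2e\cdot e-k\,c\cdot e)-1$ points of $X$ are contained in a divisor dual to $ke$.*

The second proposition is needed only for the first bullet of Theorem 1. It is proved in Section 5.

**Proposition 2.2**: *Let $X$ be a closed 4-manifold with $b^{2+}=1$, and let $J$ be tamed by a symplectic form with class $e$. If $T$ is a closed, positive $(1,1)$-current in the class $e$, then $\int_XT_{ac}\wedge T_{ac}\le e\cdot e$.*

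### c) The deductions

***Proof of Theorem 1***: Fix a sample that is described by Theorem 3 with $\mu=\sigma/(e\cdot e)$. The integral of $\Omega$ over $\frac1k\Theta_k$ is $e\cdot e$, so these currents have bounded mass. Any limit point $T$ is closed, positive and in the class $e$. Along the corresponding subsequence, $N_k^{-1/2}\Theta_k$ converges to $(2/e\cdot e)^{1/2}\,T$. Thus (1.3) reads

$$T_{ac}\wedge T_{ac}\ge\sigma. \tag{2.1}$$

Proposition 2.2 forces equality almost everywhere.

Suppose that $T'$ is a second such limit, from any sample described by Theorem 3. The arithmetic-geometric mean inequality gives $T_{ac}\wedge T'_{ac}\ge\sigma$, with equality only where $T_{ac}=T'_{ac}$. Proposition 2.2, applied to $\frac12(T+T')$, shows that equality holds almost everywhere. This proves the first bullet.

Now suppose that $\omega$ solves (1.1). By (2.1) and the same pointwise inequality,

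$$e\cdot e=\int_XT\wedge\omega\ \ge\ \int_XT_{ac}\wedge\omega\ \ge\ \int_X\omega\wedge\omega=e\cdot e. \tag{2.2}$$

Equality in the first inequality says that $T$ has no singular part. Equality in the second says that $T_{ac}=\omega$. So $\omega$ is the only limit point. ∎

***Proof of Corollary 1.1***: If $\omega$ is compatible and a multiple of its class is integral, rescale and use Proposition 2.1 and Theorem 1 with $\Omega=\omega$ and $\sigma=\omega\wedge\omega$. In general, $H^2(X;\mathbb R)$ is spanned by $\omega$ and the anti-self-dual harmonic forms of the metric $\omega(\cdot,J\cdot)$, since $b^{2+}=1$. All of these forms have type $(1,1)$. Hence $\omega$ is a $C^\infty$ limit of compatible forms with rational classes, and a diagonal argument finishes the proof. ∎

***Proof of Theorem 2***: A non-zero section is almost surely non-zero at an independent random point. So each new point lowers the dimension of the space of sections through the earlier points by one, and $D_k$ is unique.

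The currents $\frac1kD_k$ have constant mass as measured by $\omega^{n-1}$, and $N_k/k^n\to c_1(L)^n/n!$. Theorem 3 therefore gives $(T_{ac})^n\ge\omega^n$ for each limit point $T$. It follows that $T_{ac}\wedge\omega^{n-1}\ge\omega^n$, with equality only where $T_{ac}=\omega$. Since $\int T\wedge\omega^{n-1}=\int\omega^n$, the argument in (2.2) gives $T=\omega$.

As a function of $x_0$, the determinant in (1.2) is a section of $L^k$ that vanishes at $x_1,\ldots,x_{N_k}$. Its divisor is almost surely $D_k$, and the logarithm of its norm is integrable on $X^{N_k+1}$. By the Poincaré-Lelong formula, $\omega_0+dd^c\varphi_k$ is the expected value of $\frac1kD_k$. This converges to $\omega$ by dominated convergence. Take the trace and apply the Green's operator, which is compact from measures to $L^1$, to get the convergence of $\varphi_k$. ∎

The same use of dominated convergence applies to averages of the sort that Taubes considers. Assume that $\omega$ solves (1.1). Choose $N_k$ independent points from $\sigma$, and then choose a divisor through them, dual to $ke$, by any measurable rule. The expected value of $\frac1k\Theta_k$ converges to $\omega$.

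## 3. Holomorphic functions with random zeros

This section proves a version of Theorem 3 for a cube in $\mathbb C^n$. Let $P\subset\mathbb C^n$ be the unit polydisk, and let $tP$ be its dilate by $t$. Throughout, $H$ is one of the finitely many functions $\sum_j a_j|z_j|^2$ with each $a_j\in\{0,1\}$.

### a) A count of degrees of freedom

On $P$, a holomorphic function of size about $e^{kH}$ is very nearly a polynomial from a space of dimension about $(2k)^n$. The lemma below says that it cannot vanish at appreciably more random points than that.

**Lemma 3.1**: *Given $\lambda>2^n$, there exists $\varepsilon>0$ with the following significance. Let $w_1,w_2,\ldots$ be independent and uniformly distributed in $P$. Almost surely, for all large integers $k$, no holomorphic function $f$ on $3P$ obeys both of the conditions*

- *$f(w_j)=0$ for all $j\le\lambda k^n$.*
- *$\int_{3P}\big|\frac1k\log|f|-H\big|<\varepsilon$.*

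***Proof of Lemma 3.1***: The proof has four steps.

*Step 1*: Fix $b>2$ with $b^n<\lambda$. Because $b>2$, there exists $t\in(1,2)$ for which $\kappa=b\log t-(t^2-1)$ is positive. Now fix $\delta\in(0,\kappa/8)$ so small that

$$b^n\,\frac{\kappa+\delta}{\kappa-4\delta}<(1-2\delta)\lambda. \tag{3.1}$$

Suppose that $f$ obeys the second bullet, and set $u=\frac1k\log|f|$. This function is subharmonic, so $u\le H+s^2+c_0\varepsilon s^{-2n}$ on the closure of $2P$ for any $s\in(0,1)$. This bound and Markov's inequality allow $\varepsilon$ to be chosen so that

- *$u\le H+\delta$ on the closure of $2P$.*
- *The set in $P$ where $u<H-\delta$ has volume at most $\delta\,\mathrm{vol}(P)$.*

$$\tag{3.2}$$

*Step 2*: Write $f=\sum f_\alpha z^\alpha$. Cauchy's estimate and (3.2) give

$$|f_\alpha|\,r^\alpha\le e^{k(H(r)+\delta)}\quad\text{for all }r\in[0,2]^n. \tag{3.3}$$

Let $\mathcal I$ be the set of multi-indices whose entries are all less than $bk$. It has $D=\lceil bk\rceil^n$ elements. Let $m_\alpha=\sup_P|z^\alpha|e^{-kH}$. Define vectors $v(z)$ and $\mathfrak f$ in $\mathbb C^{\mathcal I}$ by

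$$v_\alpha(z)=m_\alpha^{-1}z^\alpha e^{-kH(z)},\qquad \mathfrak f_\alpha=m_\alpha f_\alpha.$$

Then $|v(z)|^2\le D$ on $P$, and $|\mathfrak f|^2\le De^{2k\delta}$ by (3.3).

For $\alpha\notin\mathcal I$ and $z\in P$, use (3.3) with $r_j=t|z_j|$ if $\alpha_j\ge bk$, and with $r_j=|z_j|$ otherwise. This gives

$$|f_\alpha z^\alpha|\,e^{-kH(z)}\le e^{k\delta}\prod_{j:\ \alpha_j\ge bk}t^{-\alpha_j}e^{k(t^2-1)}.$$

The sum of any one factor over $\alpha_j\ge bk$ is at most $c_0e^{-k\kappa}$. Therefore

$$\big|f(z)e^{-kH(z)}-\mathfrak f\cdot v(z)\big|\le c_0k^ne^{k(\delta-\kappa)}\quad\text{for }z\in P. \tag{3.4}$$

Here, the dot is the complex bilinear pairing, and $c_0$ does not depend on $k$ or $f$.

*Step 3*: This step makes no reference to $f$. Set $N=\lfloor\lambda k^n\rfloor$. For $0\le j\le N$, define a positive Hermitian form on $\mathbb C^{\mathcal I}$ and a function on $P$ by

$$G_j(\mathfrak g)=e^{-2k\kappa}|\mathfrak g|^2+\sum_{i\le j}|\mathfrak g\cdot v(w_i)|^2,\qquad q_j(z)=\sup_{\mathfrak g\ne0}\frac{|\mathfrak g\cdot v(z)|^2}{G_j(\mathfrak g)}.$$

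The formula for the determinant of a rank one perturbation says that $\det G_{j+1}=(1+q_j(w_{j+1}))\det G_j$. Since $G_N\le(1+NDe^{2k\kappa})G_0$, it follows for large $k$ that

$$\sum_{j<N}\log\big(1+q_j(w_{j+1})\big)\le2k(\kappa+\delta)D. \tag{3.5}$$

Let $B_j\subset P$ be the set where $q_j<e^{2k(\kappa-4\delta)}$. It is determined by $w_1,\ldots,w_j$. By (3.5), there are at most $D\frac{\kappa+\delta}{\kappa-4\delta}$ indices $j<N$ with $w_{j+1}\notin B_j$. Thus (3.1) has the following consequence when $k$ is large:

$$\textit{There are at least }2\delta N\textit{ indices }j<N\textit{ with }w_{j+1}\in B_j. \tag{3.6}$$

*Step 4*: Suppose that $k$ is large and that some $f$ obeys both bullets of the lemma. Then (3.4), the vanishing of $f$ at $w_1,\ldots,w_N$ and the bound on $|\mathfrak f|$ give $G_j(\mathfrak f)\le e^{2k(2\delta-\kappa)}$ for every $j\le N$. At a point of $P$ where $u\ge H-\delta$, (3.4) gives $|\mathfrak f\cdot v|\ge e^{-2k\delta}$. At such a point, $q_j\ge e^{2k(\kappa-4\delta)}$. By (3.2), every $B_j$ has volume at most $\delta\,\mathrm{vol}(P)$.

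Define $Y_j$ to be 1 if $\mathrm{vol}(B_j)\le\delta\,\mathrm{vol}(P)$ and $w_{j+1}\in B_j$, and to be 0 otherwise. By the preceding paragraph and (3.6), the existence of $f$ implies that $\sum_{j<N}Y_j\ge2\delta N$. On the other hand, the expectation of $2^{Y_j}$ given $w_1,\ldots,w_j$ is at most $1+\delta$. So the probability that $\sum_{j<N} Y_j\ge2\delta N$ is at most

$$(1+\delta)^N\,4^{-\delta N}\le\exp\big(-(\log4-1)\,\delta N\big).$$

This is summable in $k$, and the Borel-Cantelli lemma finishes the proof. ∎

### b) Divisors in a cube

Let $Q=(0,1)^{2n}\subset\mathbb C^n$, let $\beta=\sum dx_j\wedge dy_j$, and let $J_0$ be the standard complex structure. The *area* of a current of dimension $2n-2$ will always mean the integral over it of $\beta^{n-1}/(n-1)!$. Given points $x_1,\ldots,x_N$ in $Q$, define $a(x_1,\ldots,x_N)$ to be the infimum of the areas of the $J_0$-divisors in $Q$ that contain them. A union of hyperplanes shows that $a\le c_0N$.

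**Proposition 3.2**: *If $x_1,x_2,\ldots$ are independent and uniformly distributed in $Q$, then almost surely*

$$\liminf_{N\to\infty}N^{-1/n}a(x_1,\ldots,x_N)\ge n.$$

***Proof of Proposition 3.2***: The proof has two parts.

*Part 1*: Consider the complex affine isomorphisms $\Phi$ with rational coefficients that map the closure of $4P$ into $Q$. There are countably many. For each one, the sample points that fall in $\Phi(P)$ pull back to an independent, uniformly distributed sequence in $P$. Almost every sample therefore has the following two properties for all such $\Phi$:

- *The pulled back sequence obeys the conclusion of Lemma 3.1 for every $H$ and every rational $\lambda>2^n$.*
- *The proportion of $x_1,\ldots,x_N$ that lie in $\Phi(P)$ converges to the volume of $\Phi(P)$.*

$$\tag{3.7}$$

Fix such a sample and suppose that the proposition's inequality fails. Then there are integers $N_i\to\infty$ and divisors $Z_i$ containing the first $N_i$ points such that $N_i^{-1/n}Z_i$ converges to a closed, positive current $S$ on $Q$ with area less than $n$.

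The area of $S$ is at least the integral of the sum of the eigenvalues of $S_{ac}$ with respect to $\beta$. So there is a Lebesgue point $z_0$ where these eigenvalues $\gamma_1,\ldots,\gamma_n$ have sum less than $n$, and hence product less than 1. Diagonalize $S_{ac}(z_0)$ in unitary coordinates. Stretch the $j$'th axis by $(2/\pi\gamma_j)^{1/2}$ if $\gamma_j>0$, and by a large factor if $\gamma_j=0$. The result is a complex linear map $A$ and a choice of $H$ with

$$A^*S_{ac}(z_0)=dd^cH\quad\text{and}\quad\mathrm{vol}(AP)>2^n.$$

Fix a rational $\lambda$ strictly between $2^n$ and $\mathrm{vol}(AP)$.

*Part 2*: Choose rational maps $\Phi_s(w)=z_s+r_sA_sw$ with $r_s\to0$, $|z_s-z_0|\le r_s$ and $A_s\to A$. Because $z_0$ is a Lebesgue point, $r_s^{-2}\Phi_s^*S$ converges to $dd^cH$ on $4P$.

Fix a large $s$ and set $k=\lfloor r_s^2N_i^{1/n}\rfloor$. As $i\to\infty$, the current $\frac1k\Phi_s^*Z_i$ converges to $r_s^{-2}\Phi_s^*S$. By the second bullet of (3.7), more than $\lambda k^n$ of the first $N_i$ points lie in $\Phi_s(P)$ when $i$ is large.

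Choose $i=i(s)$ large enough for each $s$. This gives integers $k_s$ and divisors $Z_s'=\Phi_s^*Z_{i(s)}$ in $4P$ with three properties: $\frac1{k_s}Z_s'$ converges to $dd^cH$; the divisor $Z'_s$ contains the first $\lfloor\lambda k_s^n\rfloor$ points of the sequence pulled back by $\Phi_s$; and the conclusion of Lemma 3.1 for that sequence holds at $k=k_s$.

The currents $\frac1{k_s}Z'_s$ have locally bounded mass, so they have plurisubharmonic potentials $u_s$ that are bounded in $L^1(\frac72P)$. A subsequence converges in $L^1_{loc}$ to a function that differs from $H$ by a pluriharmonic function. Subtract the latter from each $u_s$, so that $u_s\to H$ in $L^1(3P)$. Since $dd^c(k_su_s)=Z_s'$ on a polydisk, $k_su_s=\log|f_s|$ for a holomorphic function $f_s$ with divisor $Z_s'$. For large $s$, this function obeys both bullets of Lemma 3.1, which is a contradiction. ∎

## 4. The proof of Theorem 3

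The bound in Proposition 3.2 is nearly attained, in expectation, with a fixed finite number of points. A statement about a fixed number of points survives a small change in the almost complex structure. It can then be summed over many small cubes. This is why $J$ need not be integrable.

### a) Changing the almost complex structure

Given a small $\theta>0$, define $a^\theta(x_1,\ldots,x_M)$ to be the infimum of the areas of the currents $Z$ in $Q$ with the following two properties:

- *$Z$ is a divisor for some almost complex structure $J$ on $Q$ with $|J-J_0|<\theta$.*
- *The support of $Z$ meets the open ball of radius $\theta$ about each $x_j$.*

When $\theta$ is small, the area of such a current on any set is between half of its mass and its mass. The function $a^\theta$ is upper semicontinuous and no greater than $a$, and it increases as $\theta$ decreases.

**Lemma 4.1**: *The function $a^\theta$ converges pointwise to $a$ as $\theta\to0$.*

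***Proof of Lemma 4.1***: Take $\theta_i\to0$, and take competitors $Z_i$ for $a^{\theta_i}$ whose areas converge to $\lim_{\theta\to0} a^\theta$. By the Federer-Fleming compactness theorem [F], a subsequence converges to a closed, locally integer rectifiable current $Z$ in $Q$. The limit is positive of type $(1,1)$ for $J_0$, so it is a $J_0$-divisor [K]. Its area is at most $\lim a^\theta$. It remains to see that $Z$ contains each $x_j$.

Let $y$ be a point in the support of $Z_i$. Let $\mathcal A(r)$ be the area of $Z_i$ in the ball of radius $r$ about $y$, with $r$ small enough that the ball lies in $Q$. Set $d=2n-2$. For almost every $r$, the boundary of this part of $Z_i$ has mass at most $c_0\mathcal A'(r)$. By the isoperimetric inequality [F], it bounds a current with mass at most $c_0\mathcal A'(r)^{d/(d-1)}$. Since $\beta^{n-1}$ is exact, it follows that

$$\mathcal A\le c_0(\mathcal A')^{d/(d-1)}.$$

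As $\mathcal A$ is positive, this integrates to $\mathcal A(r)\ge c_0^{-1}r^d$. Apply this bound at points of the supports that converge to $x_j$. It shows that $Z$ has positive area in every ball about $x_j$. ∎

Fix $\tau\in(0,\frac14)$. Proposition 3.2, Fatou's lemma, Lemma 4.1 and monotone convergence supply an integer $M\ge2\tau^{-3}$ and then a number $\theta>0$ such that

$$\mathbb E\,a^\theta(x_1,\ldots,x_M)\ge(1-\tau)\,n\,M^{1/n} \tag{4.1}$$

for independent, uniformly distributed points in $Q$. Fix such a pair $(M,\theta)$ for each $\tau$.

### b) Subdividing a chart

Return to the setting of Theorem 3. Call an embedding $\Psi$ of a neighborhood of the closure of $Q$ into $X$ a *$\tau$-chart* if $|\Psi^*J-J_0|<\theta$ and if $\Psi^*\mu$ is a constant multiple of the Euclidean volume form. Denote this constant by $p$.

**Lemma 4.2**: *Fix a $\tau$-chart $\Psi$. For almost every $\mu$-sample, every current $T$ as in Theorem 3 obeys*

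$$\int_{\bar Q}\Psi^*T\wedge\frac{\beta^{n-1}}{(n-1)!}\ \ge\ (1-\tau)^4\,n\,p^{1/n}. \tag{4.2}$$

***Proof of Lemma 4.2***: Given a large $N$, let $\ell$ be the integer part of $\big(pN/((1+\tau)M)\big)^{1/2n}$. Divide $Q$ into $\ell^{2n}$ open cubes with side $1/\ell$. Define a random variable $\xi_q$ for each such cube $q$ as follows. If fewer than $M$ of the points $x_1,\ldots,x_N$ lie in $\Psi(q)$, set $\xi_q=0$. Otherwise, pull back the first $M$ of them, rescale $q$ to $Q$, and let $\xi_q$ be the value of $a^\theta$ on the resulting points. Rescaling does not change $|\Psi^*J-J_0|$. So any divisor $Z$ that contains $x_1,\ldots,x_N$ obeys

$$\text{area of }\Psi^*Z\text{ in }Q\ \ge\ \ell^{2-2n}\sum_q\xi_q. \tag{4.3}$$

The number of points in $\Psi(q)$ is binomial with mean at least $(1+\tau)M$. By Chebyshev's inequality, it is less than $M$ with probability at most $(1+\tau)/(\tau^2M)\le\tau$. Given the set of indices of the points in $\Psi(q)$, the pulled back points are independent and uniformly distributed. Thus (4.1) gives

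$$\mathbb E\,\xi_q\ge(1-\tau)^2nM^{1/n}.$$

Moving one of the $N$ points changes at most two of the $\xi_q$, each by at most $c_0M$. Also, $\ell^{2n}/N$ has a positive limit. The bounded differences inequality [M] therefore says that the probability of the event

$$\sum_q\xi_q<\ell^{2n}(1-\tau)^3nM^{1/n}$$

is exponentially small in $N$. Almost surely, this event occurs for only finitely many $N$. For all other $N$, the right side of (4.3) is at least $\ell^2(1-\tau)^3nM^{1/n}$. By the definition of $\ell$, this exceeds $(1-\tau)^4n(pN)^{1/n}$ when $N$ is large.

Finally, the area measures of $N_i^{-1/n}\Psi^*Z_i$ are non-negative and converge weakly on a neighborhood of the compact set $\bar Q$. The mass of $\bar Q$ can only go up in the limit, so (4.2) follows. ∎

### c) The pointwise inequality

***Proof of Theorem 3***: Cover $X$ by finitely many coordinate charts in which $\mu$ is the Euclidean volume form. Consider all rational $\tau$, and all $\tau$-charts that are given in one of these coordinate systems by a real affine map with rational coefficients. This is a countable collection, so almost every sample obeys Lemma 4.2 for all of them. Fix such a sample, and let $T$ be as in the theorem.

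Let $y$ be a Lebesgue point of $T$, set $\gamma=T_{ac}(y)$, and suppose that $\gamma^n<n!\,\mu$ at $y$. For a constant 2-form on $\mathbb C^n$, let $\mathrm{tr}$ denote the integral over $Q$ of its product with $\beta^{n-1}/(n-1)!$. There is a complex linear map $A:\mathbb C^n\to T_yX$ that preserves volume and has $\mathrm{tr}(A^*\gamma)<n$. Indeed, if $\gamma$ is non-degenerate, choose $A$ to make the eigenvalues of $A^*\gamma$ equal; their product is less than 1. If $\gamma$ is degenerate, stretch its kernel and shrink the other directions.

Choose a rational $\tau$ with $\mathrm{tr}(A^*\gamma)<(1-\tau)^4n$. Then choose a rational, real linear map $A'$ so close to $A$ that $|A'^*J_y-J_0|<\theta$ and

$$\mathrm{tr}(A'^*\gamma)<(1-\tau)^4\,n\,(\det A')^{1/n}. \tag{4.4}$$

For small rational $r$, choose a rational point $y_r$ within distance $r$ of $y$. The map $\Psi(w)=y_r+rA'w$ is then a $\tau$-chart with $p=r^{2n}\det A'$. Because $y$ is a Lebesgue point, the left side of (4.2) is $r^2(\mathrm{tr}(A'^*\gamma)+o(1))$ as $r\to0$. The right side is $r^2$ times the right side of (4.4). This is a contradiction, so (1.3) holds at every Lebesgue point. ∎

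## 5. The volume of a positive current

This section proves Proposition 2.2. For integrable $J$, the proposition follows from Siu's decomposition [S] and Boucksom's volume inequality [Bo]. As I recall it, the argument in [OAI] also splits a current according to its density and estimates mollified intersection numbers. I claim no novelty for these ideas, and give a proof so that the article is complete.

***Proof of Proposition 2.2***: The proof has four parts. Fix a $J$-invariant metric with associated 2-form $F$, and embed $X$ isometrically in a Euclidean space. View complex tangent lines as unit 2-vectors. The letters $\xi$ and $\eta$ denote such lines, with base points $x$ and $y$ respectively. A positive current $T$ can be written as

$$T(\upsilon)=\int\upsilon(\eta)\,dm(\eta)$$

for a finite measure $m$ on the bundle of complex tangent lines. Let $\|T\|$ be the push-forward of $m$ to $X$. Parts 1-3 apply to any closed, positive $(1,1)$-current.

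*Part 1*: Let $Y$ be a vector field on $X$. Wirtinger's inequality is an equality on complex lines, and so $(\mathcal L_YF)(\eta)$ equals the divergence of $Y$ along $\eta$. Since $T$ annihilates $d(\iota_YF)$, the integral of this divergence is $\int dF(Y,\eta)\,dm$. Taking account of the second fundamental form of $X$, it follows that

$$\int\mathrm{div}_\eta Y\,dm=\int Y\cdot h(\eta)\,dm \tag{5.1}$$

for every vector field $Y$ on the Euclidean space, where $h(\eta)$ is bounded and orthogonal to $\eta$. Thus $m$ is a varifold with bounded mean curvature. Allard's monotonicity formula [A] gives the following for every $x$, with $c_0$ independent of $x$:

- *$\|T\|(B_r(x))\le c_0r^2$, and the limit $\nu(x)=\lim_{r\to0}r^{-2}\|T\|(B_r(x))$ exists.*
- *$\int|(y-x)^{\perp\eta}|^2\,|y-x|^{-4}\,dm(\eta)\le c_0$.*

$$\tag{5.2}$$

Here, $\perp\!\eta$ indicates the component orthogonal to $\eta$.

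*Part 2*: Fix finitely many vector fields that span $TX$ at every point. Let $\phi_v$ be the time one flow of their linear combination with coefficient vector $v$. Fix a smooth, compactly supported probability density $\rho$ that is positive at $v=0$. For small $r$, the current

$$T_r=\int\phi_{rv}^*T\,\rho(v)\,dv$$

is a smooth, closed 2-form that is cohomologous to $T$. It converges to $T_{ac}$ at each Lebesgue point as $r\to0$.

The map $v\mapsto\phi_{rv}(x)$ is a submersion on the support of $\rho$. It pushes $\rho\,dv$ forward to a measure with density $K_r(x,y)\le c_0r^{-4}$. This density vanishes where $|x-y|>c_0r$, and it is at least $c_0^{-1}r^{-4}$ where $|x-y|<c_0^{-1}r$. Moreover,

$$T_r(\xi)=\int K_r(x,y)\,\big\langle(\phi_{rv})_*\xi\wedge\eta\big\rangle\,dm(\eta),$$

where the brackets indicate the average over those $v$ with $\phi_{rv}(x)=y$, and 4-vectors are identified with numbers using the volume form.

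Any two unit, simple 2-vectors $\xi'$ and $\eta$ at $y$ obey

$$\xi'\wedge\eta=\tfrac12|\xi'-\eta|^2-|(\xi'-\eta)^+|^2,$$

with $+$ denoting the self-dual part. All complex lines at $y$ have the same self-dual part. The simple 2-vector $(\phi_{rv})_*\xi$ is within $c_0r$ of $\xi$, and so it is within $c_0r$ of a complex line at $y$. Hence $(\phi_{rv})_*\xi\wedge\eta\ge\frac18|\xi-\eta|^2-c_0r^2$, and

$$T_r(\xi)\ \ge\ c_0^{-1}r^{-4}\int_{|x-y|<r/c_0}|\xi-\eta|^2\,dm(\eta)\ -\ c_0r^{-2}\,\|T\|(B_{c_0r}(x)). \tag{5.3}$$

The integral of the left side with respect to $dm(\xi)$ is $[T]\cdot[T]$. By (5.2), and after rescaling $r$, it follows that

$$\iint_{|x-y|<r}|\xi-\eta|^2\,dm(\xi)\,dm(\eta)\le c_0r^4. \tag{5.4}$$

Suppose in addition that $\nu=0$ almost everywhere with respect to $\|T\|$. Then the last term in (5.3) converges to zero in $L^1(m)$ by dominated convergence. Add this term to both sides of (5.3), and apply Fatou's lemma to the resulting non-negative function, keeping only the part of $m$ that represents $T_{ac}$. This gives

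$$[T]\cdot[T]\ \ge\ \int_XT_{ac}\wedge T_{ac}\qquad\text{if }\nu=0\ \ \|T\|\text{-almost everywhere.} \tag{5.5}$$

*Part 3*: Let $R$ be the restriction of $T$ to the set where $\nu=0$. This part proves that $R$ is closed.

Fix a smooth, non-negative function $\psi$ on $[0,\infty)$ with support in $[0,1)$ and integral 1. Write $\psi_r=\psi(|y-x|^2/r^2)$ and set $\nu_r(x)=r^{-2}\int\psi_r\,dm(\eta)$. These functions are smooth and uniformly bounded, and they converge pointwise to $\nu$.

Let $w$ be a unit vector in the line $\xi$. With the gradient taken in $y$,

$$d\nu_r(w)=-r^{-2}\int w\cdot\nabla\psi_r\,dm,\qquad w\cdot\nabla\psi_r=\mathrm{div}_\eta(\psi_rw)+w^{\perp\eta}\cdot\nabla\psi_r.$$

Apply (5.1) to the divergence term. Since $h(\eta)$ is orthogonal to $\eta$ and $|w^{\perp\eta}|\le c_0|\xi-\eta|$, the result is

$$|d\nu_r(w)|\le c_0r^{-2}\int_{|x-y|<r}|\xi-\eta|\,\Big(1+r^{-2}|(y-x)^{\perp\eta}|\Big)\,dm(\eta).$$

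Integrate over $\xi$, and use the Cauchy-Schwarz inequality with (5.4), to see that

$$\Big(\int\big|d\nu_r|_\xi\big|\,dm(\xi)\Big)^2\le c_0\int dm(\xi)\int_{|x-y|<r}\Big(1+\frac{|(y-x)^{\perp\eta}|^2}{|y-x|^4}\Big)\,dm(\eta).$$

By (5.2), the inner integral on the right is uniformly bounded, and it tends to zero with $r$ for every $x$. So the left side tends to zero.

Now fix $j>0$ and a smooth 1-form $\alpha$. Since $T$ is closed,

$$T(e^{-j\nu_r}d\alpha)=j\,T(e^{-j\nu_r}d\nu_r\wedge\alpha).$$

The right side tends to zero with $r$, and so $e^{-j\nu}T$ is closed. Let $j\to\infty$ to conclude that $R$ is closed.

*Part 4*: The function $\nu$ vanishes at each Lebesgue point of $T$, so $R_{ac}=T_{ac}$. Since $\|R\|\le\|T\|$, the density of $R$ vanishes $\|R\|$-almost everywhere. Thus (5.5) applies to $R$.

Let $\Omega$ be a taming form with class $e$. Both $R$ and $T-R$ are positive, so

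$$0\le e\cdot[R]=R(\Omega)\le T(\Omega)=e\cdot e.$$

Because $b^{2+}=1$, the intersection form is negative definite on the orthogonal complement of $e$. Therefore

$$\int_XT_{ac}\wedge T_{ac}\ \le\ [R]\cdot[R]\ \le\ \frac{(e\cdot[R])^2}{e\cdot e}\ \le\ e\cdot e.\qquad∎$$
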